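# Ideal primality is EXPSPACE-complete, and the Bayer–Mumford regularity conjecture fails

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is EXPSPACE-hard to decide whether an ideal generated by quadrics is prime, matching the known upper bound. It is already EXPSPACE-hard to decide whether a minimal differential primary decomposition consists of one operator or two. We also construct homogeneous prime ideals in $O(n)$ variables, generated in degree at most 6, with regularity at least $2^{2^n}$. This disproves the single exponential bound conjectured by Bayer and Mumford.

## 1. Introduction

The *arithmetic multiplicity* of an ideal $I$ in a polynomial ring $S$ is
$$\operatorname{amult}(I)=\sum_{\mathfrak p\in\operatorname{Ass}(S/I)}\operatorname{length} H^0_{\mathfrak p}(S_{\mathfrak p}/I_{\mathfrak p}).$$
Cid-Ruiz and Sturmfels [CRS] identify it with the number of operators in a minimal differential primary decomposition. They propose it as a measure of the complexity of a scheme, and they call for efficient methods to compute such decompositions. The most basic task is to recognize when one operator suffices, that is, when $I$ is prime. We determine the complexity of this task, and show how complicated an ideal can be even when it is prime.

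### Previous results

**Primality.** Ideal membership is EXPSPACE-hard by Mayr and Meyer [MM]. Their ideals have many components whatever the answer, so this says nothing about primality. Deciding whether integer polynomials generate a prime ideal over $\mathbb C$ was known to be coNP-hard and to lie in EXPSPACE; see Garg, Oliveira and Saxena [GOS, §1]. Under GRH, they place the problem in the polynomial hierarchy for ideals promised to be radical or equidimensional Cohen–Macaulay.

**Regularity.** A homogeneous ideal in $N\ge2$ variables generated in degree at most $d$ has regularity at most $(2d)^{2^{N-2}}$ [CS], and doubly exponential growth occurs [MM, BS]. Smooth complex varieties satisfy a linear bound [BEL]. Bayer and Mumford [BM, §3] conjectured a single exponential bound $d^{O(N)}$ for all reduced equidimensional ideals.

Chistov [Ch] and McCullough–Peeva [MP] constructed primes of doubly exponential regularity, but these also have generators of doubly exponential degree. Ullery [U] constructed ideals whose high regularity appears late in the resolution, at the cost of many variables. To my knowledge, the conjecture has remained open.

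### New results

Call an ideal *geometrically prime* if it stays prime under every field extension.

**Theorem A.** *Let $k=\mathbb Q$ or a finite prime field. Given quadratic forms over $k$ generating an ideal $J$, it is EXPSPACE-hard, under polynomial-time many-one reductions, to distinguish the following cases:*

1. *$J$ is geometrically prime, so $\operatorname{amult}(J)=1$;*
2. *$J$ has one minimal and one embedded prime, and $\operatorname{amult}(J)=2$.*

*Hence testing whether an ideal is prime, radical, primary or unmixed is EXPSPACE-hard.*

Both cases persist over extension fields. With the known upper bound, ideal primality testing is therefore EXPSPACE-complete. By the space hierarchy theorem, no polynomial-space algorithm computes even the size of a minimal differential primary decomposition.

**Theorem B.** *Let $k$ be any field and $n\ge1$.*

1. *There is a homogeneous, geometrically prime ideal in a standard graded polynomial ring with $O(n)$ variables, generated in degree at most $6$, of regularity at least $2^{2^n}$.*
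2. *Fix $q\ge1$ and put $d=4q+3$. There is a homogeneous, geometrically prime ideal in $O(n^d)$ variables that satisfies property $N_q$ and has regularity at least $2^{2^n}/d$.*

Property $N_q$ means that the ideal is generated by quadrics and that its next $q-1$ syzygy matrices are linear. By contrast, monomial ideals with property $N_2$ have at most logarithmic regularity; see [CKV].

The construction has a simpler by-product.

**Theorem C.** *Over any field there are ideals generated by $O(n)$ quadrics in $O(n)$ variables with at least $2^{2^n}$ associated primes.*

Swanson [Sw] left open whether the Mayr–Meyer ideals have doubly exponentially many associated primes. We do not decide this for those particular ideals.

### Method

We use repeated squaring of counters, as do Lipton [L] and Mayr–Meyer. The difficulty is to control all first syzygies, including those that come from meaningless configurations of the counters.

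We construct a finite-dimensional noncommutative algebra $\Lambda$ and a single graded bimodule $B$ (§§3–4). Tensoring with $B$ turns a counter module of capacity $s$ into one of capacity at least $s^2$, plus "inert" summands that create no new syzygies at any later stage. Iterated tensor products of $B$ fit inside a small commutative quadratic algebra (§5). Its low-degree syzygies fail to generate exactly when a given machine accepts (§6). The Rees-like algebras of [MP] convert this into primality (§7).

## 2. Preliminaries

Fix a field $k$ and an integer $r\ge2$. The value $r=2$ suffices except for Theorem B(2). Implied constants may depend on $k$ and $r$. Unlabelled tensor products are over $k$, and $[r]=\{0,\dots,r\}$. Unit vectors are written $\mathbf 1_b$.

For a graded module $M$ over a polynomial ring, not necessarily finitely generated, put
$$t_i(M)=\sup\{j:\operatorname{Tor}_i(M,k)_j\ne0\}.$$
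In the standard grading, call $M$ *$r$-linear* if $t_i(M)\le i$ for all $i\le r$. We use three standard facts.

**(F1)** If $\cdots\to C_1\to C_0$ is a complex with $H_j(C)=0$ for $0<j<i$, then $t_i(H_0(C))\le\max_{0\le j\le i}t_{i-j}(C_j)$.

**(F2)** A module that is $r$-linear over the subring generated by some of the variables is $r$-linear. This follows from the long exact sequence of Koszul homology, adding one variable at a time.

**(F3)** Let $X$ be a nonnegatively graded module over $k[W]=\operatorname{Sym}W$. The Koszul complex of the elements $w\otimes1-1\otimes w$ on $k[W]\otimes X$ is a free resolution of $X$. It has a subcomplex $K(X)$ with terms
$$K_i(X)=k[W]\otimes{\textstyle\bigwedge^iW}\otimes X_{\le r-i},\qquad 0\le i\le r,$$
which depends only on $X/X_{>r}$. If $X$ is $r$-linear, then
$$H_0(K(X))=X,\qquad H_i(K(X))=0\quad(0<i<r).$$
Indeed, the quotient of the resolution by $K(X)$ is filtered by the complexes $k[W]\otimes(\bigwedge^\bullet W\otimes X)_j$ with $j>r$. These have no homology in homological degrees at most $r$.

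## 3. Counter modules

Put $p=(r+1)^3$. For $s>r$, let $T_s$ be the vector space with basis
$$\{\gamma\in\mathbb N^p: s-r\le|\gamma|\le s\}.$$
The *layer* of $\gamma$ is $s-|\gamma|\in[r]$. Define the following operators on $T_s$.

- For $1\le b\le p$, put $v_b\gamma=\gamma-\mathbf 1_b$ if this is a basis element, and $v_b\gamma=0$ otherwise.
- For $\ell\in[r]$ and $\tau\subseteq\{1,\dots,p\}$, let $\pi_{\ell,\tau}$ be the projection onto the basis elements of layer $\ell$ and support exactly $\tau$.

Let $\Gamma\subseteq\prod_{s>r}\operatorname{End}(T_s)$ be the algebra they generate. It is finite-dimensional: the $\pi_{\ell,\tau}$ are orthogonal idempotents with sum 1, and every word with more than $r$ letters $v_b$ vanishes. By definition, *an identity between matrices over $\Gamma$ holds as soon as it holds on every $T_s$.*

Put
$$e_0=(2p+1)(3r+1),\qquad \phi(t)=2(t+e_0+1)^2-1.$$
Let $Z$ be the disjoint union of the bases of $T_{\phi(t)}$ for $t\ge0$, the $t$-th basis having degree $t$. Although $\phi$ is quadratic, the next lemma generates $Z$ by finitely many operations of degree one.

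**Lemma 1.** *The set $Z$ has a partition into finitely many "cells". Each cell $c$ has a finite set $\operatorname{Col}(c)$ of "colours", acting on $c$ by commuting maps $x\mapsto ux$ of degree one, such that:*

1. *Layer and support are constant on $c$.*
2. *As a graded module over the polynomial ring $k[\operatorname{Col}(c)]$, the span $kc$ is isomorphic to $k[\operatorname{Col}(c)]_{\ge d}(d)$ for some $d\ge0$. In particular, it is $r$-linear.*
3. *Each $v_b$ either vanishes on $c$, or maps $c$ into one cell $c'$ with $\operatorname{Col}(c)\subseteq\operatorname{Col}(c')$. In the latter case, $v_b(ux)=u(v_bx)$ for $x\in c$ and $u\in\operatorname{Col}(c)$.*

*Proof.* For $e>r$ put $L(e)=2(e+1)^2-1$. Label the integers $0,\dots,L(e)$ by triples $(h,\pm,l)$ with $0\le h,l\le e$:
$$(h,+,l)\mapsto 2(e+1)h+l,\qquad (h,-,l)\mapsto 2(e+1)h+2e+1-l.$$
Subtracting 1 from a positive integer is then given by
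$$\begin{aligned}
(h,+,l)&\mapsto(h,+,l-1)\quad(l>0),& (h,+,0)&\mapsto(h-1,-,0),\\
(h,-,l)&\mapsto(h,-,l+1)\quad(l<e),& (h,-,e)&\mapsto(h,+,e).
\end{aligned}\tag{1}$$

Let $\gamma$ be a basis element of $T_{L(e)}$ of layer $\ell$. Let $(h_b,\epsilon_b,l_b)$ label the partial sum $n_b=\gamma_1+\dots+\gamma_b$. The *code* of $\gamma$ consists of the signs $\epsilon_b$ and the vector
$$z=(0,h_1,l_1,\dots,h_p,l_p,e)\in\mathbb Z^{2p+2}.$$
The codes of layer $\ell$ are characterized by
$$0\le h_b,l_b\le e,\qquad n_1\le\dots\le n_p,\qquad (h_p,\epsilon_p,l_p)=(e,-,\ell).\tag{2}$$

A *gap* of $z$ is the difference between two consecutive distinct values of its coordinates. Put $\rho_\ell=3r+1-2\ell$, so that $\rho_\ell>r$. Call a gap *wide* if it is at least $\rho_\ell$. The *type* of a code records its layer, its signs, the weak ordering of the coordinates of $z$, and the number $\min(g,\rho_\ell)$ for each gap $g$. There are finitely many types.

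The signs and the weak ordering determine all comparisons among $0,n_1,\dots,n_p$. Hence they determine the support of $\gamma$. Also, no wide gap lies between $0$ and $l_p=\ell$. So changing the sizes of the wide gaps, while keeping them wide, preserves (2) and the type.

The *colour* of a wide gap is the $0/1$ vector that indicates the coordinates above it. Adding this vector to $z$ enlarges that gap by one, fixes the other gaps, and increases $e$ by one. Thus the codes of a type that has a wide gap are exactly
$$z^0+\sum_u m_uu,\qquad m_u\in\mathbb N,$$
with unique coefficients $m_u$. Here $u$ runs over the colours of the type, and every wide gap of $z^0$ equals $\rho_\ell$.

There are at most $2p+1$ gaps, and they sum to $e$. Hence $z^0$ has $e\le e_0$, and every code with $e\ge e_0$ has a wide gap. Since $\phi(t)=L(t+e_0)$, the set $Z$ consists of the codes with $e\ge e_0$. Partition it by type, and let colours act by addition. This gives assertions 1 and 2.

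Suppose $v_b$ does not vanish on a type. It subtracts 1 from $n_b,\dots,n_p$, and the type determines which rule in (1) applies to each. So $v_b$ makes a fixed change of signs and translates $z$ by a fixed vector with entries in $\{-1,0,1\}$. After this translation, the coordinates above a wide gap still exceed those below it by at least $\rho_\ell-2=\rho_{\ell+1}$. Every colour of $z^0$ is therefore a colour of $v_bz^0$, and
$$v_b\Big(z^0+\sum m_uu\Big)=v_bz^0+\sum m_uu .$$
This gives assertion 3. ∎

Write $\ell(c)$ for the layer of a cell. Partially order the cells by
$$c<c'\iff \ell(c)<\ell(c')\ \text{ and }\ \operatorname{Col}(c)\subseteq\operatorname{Col}(c').$$

## 4. A bimodule that squares counters

Let $\Pi$ be the incidence algebra of the poset of nonempty subsets of $[r]$. Its left modules are the covariant functors from this poset to vector spaces, and its right modules are the contravariant functors.

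For any $U\subseteq[r]$, let $\Pi_U$ be the subfunctor of the constant functor $k$ with $\Pi_U(V)=k$ if $U\subseteq V$, and $\Pi_U(V)=0$ otherwise. The $\Pi_U$ with $U\neq\emptyset$ are the indecomposable projectives, and they satisfy $G\otimes_\Pi\Pi_U=G(U)$. The constant functor $\Pi_\emptyset$ has the projective resolution
$$0\to\Pi_{[r]}\to\cdots\to\bigoplus_{|U|=2}\Pi_U\to\bigoplus_{|U|=1}\Pi_U,\tag{3}$$
whose value at $V$ is the chain complex of the simplex on $V$.

Put
$$\Lambda=\Gamma\otimes\Pi,\qquad \Theta_s=T_s\otimes\Pi_\emptyset.$$
A left $\Lambda$-module is *inert* if it is a direct sum, possibly empty, of modules $M\otimes\Pi_U$, where $M$ is any $\Gamma$-module and $U\ne\emptyset$. In particular, $\Lambda$ is inert.

Let $K=(K_r\to\dots\to K_0)$ be a complex of projective right $\Gamma$-modules. Define a right $\Lambda$-module $\widehat K$ by $\widehat K(\{0,\dots,i\})=K_i$, with value 0 on all other subsets. The maps between consecutive initial segments are the differentials of $K$, and all other non-identity maps are zero. This is a functor because $K$ is a complex.

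**Lemma 2.** *Let $M$ be a left $\Gamma$-module. If $U\neq\emptyset$, then $\widehat K\otimes_\Lambda(M\otimes\Pi_U)=\widehat K(U)\otimes_\Gamma M$ and the higher Tor groups vanish. Moreover,*
$$\operatorname{Tor}^\Lambda_i(\widehat K,M\otimes\Pi_\emptyset)=H_i(K\otimes_\Gamma M).$$
*These identifications are natural in $K$.*

*Proof.* For the first assertion, take a projective resolution of $M$ over $\Gamma$, tensor it with $\Pi_U$, and use that $\widehat K(U)$ is projective. Consequently, the tensor product of $M$ with (3) computes the Tor groups in the second assertion. Applying $\widehat K\otimes_\Lambda-$ to it gives $K\otimes_\Gamma M$, up to signs. ∎

**Proposition 3.** *There are a polynomial ring $k[W]$ and a finitely generated graded $k[W]$-module $B$, generated in degree $1$ with a linear resolution. The module $B$ carries a degree-preserving, $k[W]$-linear $\Lambda$-bimodule structure such that:*

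1. *$\operatorname{Tor}_i^\Lambda(B,M)=0$ for $0<i<r$ if $M$ is inert or $M=\Theta_s$.*
2. *If $M$ is inert, then every $B_j\otimes_\Lambda M$ is inert.*
3. *The module $B_j\otimes_\Lambda\Theta_s$ is inert for $j<s-r+1$, is isomorphic to $\Theta_{\phi(s)}$ for $j=s-r+1$, and is zero for $j>s-r+1$.*

*Proof.* We first construct the desired output $X^s$. We then show that the beginning of its resolution can be written in terms of $T_s$, uniformly in $s$.

**Step 1: the modules $X^s$.** A *place* is a triple $a=(c,i,\mu)$, where $c$ is a cell and $i,\mu\in[r]$. A set $\sigma$ of places is a *face* if the cells occurring in it form a chain. Let $U(\sigma)$ be the set of second entries of its places.

Let $T^\sigma_t\subseteq T_{\phi(t)}$ be spanned by the basis elements whose cell is greater than or equal to every cell occurring in $\sigma$. By Lemma 1, this is a $\Gamma$-submodule. Put
$$Y_t^\sigma=T_t^\sigma\otimes\Pi_{U(\sigma)}.$$
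Then $Y_t^\emptyset=\Theta_{\phi(t)}$, while $Y_t^\sigma$ is inert for $\sigma\ne\emptyset$. If $\sigma'\subseteq\sigma$, then $Y_t^\sigma\subseteq Y_t^{\sigma'}$.

If $u$ is a colour of a cell occurring in $\sigma$, then it is a colour of every cell contributing to $T_t^\sigma$. By Lemma 1, it defines a $\Lambda$-linear map $u:Y_t^\sigma\to Y_{t+1}^\sigma$.

For $s>r$ define $X^s=\bigoplus_{t=0}^sX^s_t$ by
$$X^s_t=\bigoplus_{|\eta|=s-t}Y_t^{\operatorname{supp}\eta}\otimes k\eta ,$$
where $\eta$ runs over the $\mathbb N$-valued functions on places whose support is a face. Thus
$$X^s_t\text{ is inert for }t<s,\qquad X^s_s=\Theta_{\phi(s)}.\tag{4}$$

Let $W$ have a basis element $w_{a,u}$ for each place $a=(c,i,\mu)$ and each $u\in\operatorname{Col}(c)$. Define
$$w_{a,u}(y\otimes\eta)=\begin{cases}uy\otimes(\eta-\mathbf 1_a)&\text{if }\eta_a>0,\\0&\text{otherwise.}\end{cases}$$
These operators are $\Lambda$-linear and commute, so $X^s$ is a graded $k[W]$-module. The space $W$ is finite-dimensional and independent of $s$.

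**Step 2: $X^s$ is $r$-linear.** As a $k[W]$-module, $X^s$ is a direct sum of modules $X(c,V)$, indexed by cells $c$ and nonempty $V\subseteq[r]$. A basis of $X(c,V)$ consists of the $x\otimes\eta$ such that:

- $x\in c$ and $\deg x+|\eta|=s$;
- $\operatorname{supp}\eta$ is a face whose cells are all $\le c$;
- $U(\operatorname{supp}\eta)\subseteq V$.

Choose $i\in V$ and put $a_\mu=(c,i,\mu)$ for $\mu\in[r]$. The last two conditions do not depend on the values $\eta_{a_\mu}$. Restrict scalars to the variables $w_{a_\mu,u}$, and split $X(c,V)$ according to the other values of $\eta$.

Each summand has the form $\Phi(\mathcal E)$, where
$$\mathcal E=\bigotimes_{\mu=0}^r k[\nu_\mu^{\pm1}]/\nu_\mu k[\nu_\mu],\qquad \Phi(N)=\bigoplus_{t\ge0}(kc)_t\otimes N_{t-s'}$$
for some integer $s'$. Here $\deg\nu_\mu=1$, and $w_{a_\mu,u}$ acts as $u\otimes\nu_\mu$. The functor $\Phi$ is exact on graded $k[\nu_0,\dots,\nu_r]$-modules.

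Resolve $\mathcal E$ by the tensor product of the $r+1$ complexes $\nu_\mu k[\nu_\mu]\to k[\nu_\mu^{\pm1}]$. In homological degrees at most $r$, each term is a direct sum of modules $N$ on which some $\nu_\mu$ acts bijectively.

For such $N$ and $\mu$, we have $\Phi(N)\cong kc\otimes N_{-s'}$ over $k[w_{a_\mu,u}:u\in\operatorname{Col}(c)]$. This is a direct sum of copies of $kc$. So $\Phi(N)$ is $r$-linear by Lemma 1 and (F2). Then $\Phi(\mathcal E)$ is $r$-linear by (F1), and $X(c,V)$ is $r$-linear over $k[W]$ by (F2).

**Step 3: a description independent of $s$.** Identify $[r]^3$ with $\{1,\dots,p\}$. For a place $a=(c,i,\mu)$ put $\bar a=(\ell(c),i,\mu)$. A chain has at most one cell in each layer, so $a\mapsto\bar a$ is injective on every face $\sigma$. Write $\bar\sigma$ for the image.

For $t\le r$, the functions $\eta$ with support $\sigma$ and $|\eta|=s-t$ therefore correspond to the basis of $\pi_{t,\bar\sigma}T_s$. This is what allows the construction to be iterated: there are many places, but each $\eta$ needs only $p$ counters.

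For $0\le t\le r$ define the $(\Lambda,\Gamma)$-bimodule
$$\mathbb X_t=\bigoplus_{\sigma\ne\emptyset}Y_t^\sigma\otimes\pi_{t,\bar\sigma}\Gamma ,$$
summing over nonempty faces. It is finite-dimensional and projective over $\Gamma$. Since $s>r$, we have $\mathbb X_t\otimes_\Gamma T_s=X^s_t$.

Let $w_{a,u}$ act on the $\sigma$-summand of $\mathbb X_t$ by zero if $a\notin\sigma$ or $t=r$. Otherwise let it act by
$$y\otimes g\longmapsto\sum_{\sigma'}uy\otimes\pi_{t+1,\bar\sigma'}\,v_{\bar a}\,g .$$
Here $\sigma'$ runs over the nonempty members of $\{\sigma,\sigma\setminus\{a\}\}$, and each term lies in the $\sigma'$-summand.

These are bimodule maps. After tensoring with any $T_s$, they give the action of $w_{a,u}$ on $X^s/X^s_{>r}$. They are given by matrices over $\Gamma$, so they commute, by the definition of $\Gamma$. Thus $\mathbb X=\bigoplus_t\mathbb X_t$ is a $k[W]$-module.

The complex $K=K(\mathbb X)$ of (F3) consists of projective right $\Gamma$-modules, carries a left action of $\Lambda\otimes k[W]$, and satisfies
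$$K\otimes_\Gamma T_s=K(X^s)\qquad\text{for all }s>r.$$

**Step 4: the bimodule.** By Lemma 2, Step 2 and (F3),
$$\widehat K\otimes_\Lambda\Theta_s=X^s,\qquad \operatorname{Tor}_i^\Lambda(\widehat K,\Theta_s)=0\quad(0<i<r).$$
For $U\neq\emptyset$, the higher Tor groups of $\widehat K$ with $M\otimes\Pi_U$ vanish. Each graded piece of $\widehat K(U)\otimes_\Gamma M$ is a direct sum of modules $Y_t^\sigma\otimes\pi_{t,\bar\sigma}M$ with $\sigma\neq\emptyset$, so it is inert.

Over $k[W]$, the module $\widehat K$ is free of finite rank, with generators in degrees at most $r$. Its truncation in degrees at least $r$ is a direct sum of shifted powers of the maximal ideal, so it has a linear resolution. Let $B$ be this truncation, with degree $r$ renumbered as degree 1. Tor over $\Lambda$ is computed degree by degree, so all three assertions follow, using (4). ∎

## 5. Quadratic algebras with controlled syzygies

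Put $s_0=r+4$ and $s_{i+1}=\phi(s_i)$. Since $\phi(s)-r\ge(s-r)^2$, we have $s_i-r\ge2^{2^{i+1}}$. Fix $n\ge1$ and put
$$\delta=1+\sum_{i=0}^{n-1}(s_i-r+1)>2^{2^n}\ge 4.$$

A *terminal complex* is a degree-preserving map $E=(E_1\to E_0)$ of graded modules over a polynomial ring $k[W^{n+1}]$, subject to two conditions:

- each $E_i$ is finitely generated in degree 1 and has a linear resolution;
- $E$ carries a commuting, degree-preserving right $\Gamma$-action for which each $E_i$ is projective.

We allow $W^{n+1}=0$ and $E=0$.

Given $E$, define modules $B^0,\dots,B^{n+1}$ as follows. Let $B^0=\Theta_{s_0}$, placed in degree 1, with $W^0=0$. For $1\le i\le n$, let $B^i$ be a copy of $B$ over its own polynomial ring $k[W^i]$. Let $B^{n+1}=\widehat E$.

Let $R^i=k[W^i]\oplus B^i$ be the commutative ring in which $B^i$ is an ideal of square zero. It is the quotient of $S^i=\operatorname{Sym}(W^i\oplus B^i_1)$ by an ideal generated by quadrics. Put $S=\bigotimes_iS^i$ and define
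$$A=S/I=\frac{R^{n+1}\otimes\dots\otimes R^0}{\big((b\lambda)\,b'-b\,(\lambda b')\ :\ b\in B^{i+1}_1,\ b'\in B^i_1,\ \lambda\in\Lambda,\ 0\le i\le n\big)} .$$
The ideal $I$ is generated by quadrics. For fixed $E$, there are $O(n)$ variables and $O(n)$ quadrics.

**Proposition 4.** *There is a complex $\cdots\to C_1\to C_0$ of finitely generated graded $S$-modules with $H_0(C)=A$ such that:*

1. *$t_h(C_j)\le2h+2j$ for all $h,j$.*
2. *For $0<j<r$, we have $H_j(C)\cong H_j(E\otimes_\Gamma T_{s_n})(-\delta)$ as graded vector spaces.*

*Moreover, $H_0(E\otimes_\Gamma T_{s_n})(-\delta)$ is a direct summand of $A$ over $k[W^{n+1}]$. If $E=0$ and $W^{n+1}=0$, then $A$ has a nonzero socle element of degree $\delta$.*

*Proof.* Let $C_j$ be the direct sum, over $j_0+\dots+j_n=j$, of the modules
$$L^{n+1}\otimes\Lambda^{\otimes j_n}\otimes L^n\otimes\dots\otimes L^1\otimes\Lambda^{\otimes j_0}\otimes L^0 .$$
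Here $L^i=B^i$ if a factor $\Lambda$ is adjacent to position $i$, and $L^i=R^i$ otherwise. The differential is the signed sum of the bar differentials, followed where necessary by the inclusions $B^i\subset R^i$. It is $S$-linear because the $\Lambda$-actions on $B^i$ are $R^i$-linear. By construction, $H_0(C)=A$.

Over $S^i$, the modules $B^i(1)$ and $k[W^i]$ have linear resolutions. Hence $t_h(B^i)\le 2h+1$ and $t_h(R^i)\le2h$. A summand of $C_j$ has at most $2j$ factors $B^i$, so the Künneth formula gives assertion 1.

The decompositions $R^i=k[W^i]\oplus B^i$ split $C$, over $\bigotimes_i k[W^i]$, into summands indexed by the subsets $\Omega\subseteq\{0,\dots,n+1\}$. The set $\Omega$ records the positions occupied by $B^i$. Its summand is the tensor product over $k$ of the rings $k[W^i]$ with $i\notin\Omega$ and of bar complexes computing
$$B^j\otimes^{\mathbf L}_\Lambda\cdots\otimes^{\mathbf L}_\Lambda B^i,\tag{5}$$
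one for each maximal interval $\{i,\dots,j\}$ of $\Omega$.

Suppose a complex $N$ in nonnegative homological degrees has no homology in degrees $1,\dots,r-1$. For any right module $G$, the hyper-Tor spectral sequence then gives
$$H_h(G\otimes^{\mathbf L}_\Lambda N)=\operatorname{Tor}_h^\Lambda(G,H_0(N))\qquad(h<r).\tag{6}$$
Also, $B=B\otimes_\Lambda\Lambda$ is inert as a left module. So Proposition 3 and induction show the following for $j\le n$:

- The complex (5) has no homology in degrees $1,\dots,r-1$.
- If $i>0$, its $H_0$ is inert.
- If $i=0$, its $H_0$ is the direct sum of an inert module and one copy of $\Theta_{s_j}$. This copy is the component in which $B^h$ has degree $s_{h-1}-r+1$ for each $1\le h\le j$.

For $i=0$ and $j=n$, that copy lies in total degree $\delta$.

For intervals ending at $n+1$, apply (6) and Lemma 2. Inert summands contribute no higher homology. Thus only the full interval can have homology in degrees $1,\dots,r-1$, and this homology comes from $\Theta_{s_n}$. This proves assertion 2 and the direct summand statement.

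Finally let $E=0$ and $W^{n+1}=0$. Consider the copy of $\Theta_{s_n}$ in the summand $\Omega=\{0,\dots,n\}$ of $A$. It is killed by each $B^i$, since $(B^i)^2=0$. It is killed by each $W^i$, since $B_{s-r+2}\otimes_\Lambda\Theta_s=0$. So it lies in the socle. ∎

Let $f_1,\dots,f_m$ be a basis of $I_2$. Let $\operatorname{Syz}\subseteq S(-2)^m$ be their syzygy module, and let $\operatorname{Syz}'$ be the submodule generated by the syzygies of degree at most 4.

**Corollary 5.** *We have $\operatorname{Syz}/\operatorname{Syz}'\cong H_1(C)$. If $E=0$, then $\operatorname{Syz}=\operatorname{Syz}'$ and $t_i(A)\le2i$ for $i\le r$.*

*Proof.* Let $F$ be a minimal graded free resolution of the complex $C$. By Proposition 4(1) and the hyper-Tor spectral sequence, $F_i$ is generated in degrees at most $2i$. We have $F_0=S$, and $F_1$ maps onto $I$.

The module $H_1(F)=H_1(C)$ vanishes in degrees at most 4. So the kernel of $F_1\to I$ agrees with the image of $F_2$ in those degrees. It follows that $F_1\to I$ is a minimal free cover, and that the image of $F_2$ is $\operatorname{Syz}'$. This proves the isomorphism. The rest follows from Proposition 4 and (F1). ∎

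## 6. Two terminal complexes

### Counter machines

Consider a deterministic machine with three counters. Each non-halting state has one instruction, of one of two forms:

- increment counter $j$ and go to a specified state;
- if counter $j$ is zero, go to a specified state; otherwise decrement it and go to another specified state.

Each halting state is accepting or rejecting.

We use the standard simulation of Turing machines by counter machines, which stores the two halves of the tape as integers [FMR, MM]. Fix a language in EXPSPACE. From a word, one can compute in polynomial time an integer $n$, in unary, and a three-counter machine $\mathcal M$ with the following property. Started with zero counters, $\mathcal M$ halts within $2^{2^n}$ steps, and it accepts exactly when the word lies in the language.

**Lemma 6.** *From $\mathcal M$ one can construct in polynomial time a terminal complex $E$, with $W^{n+1}=0$, such that $H_1(E\otimes_\Gamma T_{s_n})$ has dimension $1$ if $\mathcal M$ accepts, and dimension $0$ otherwise.*

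*Proof.* Write $s=s_n$. A *configuration* is a pair $(\xi,\beta)$, where $\xi$ is a state and $\beta$ is a basis element of $T_s$ of layer 1 with support in $\{1,\dots,5\}$. Coordinates 1, 2, 3 are the counters. Coordinate 4 is a supply of tokens, and coordinate 5 holds discarded tokens.

Each transition moves one token from a coordinate $a$ to a coordinate $b$. An increment of counter $j$ uses $(a,b)=(4,j)$. A decrement uses $(j,5)$. A successful zero test uses $(4,5)$ and requires $\beta_j=0$.

The configuration graph has out-degree at most one. It has no directed cycles, because $\beta_1+\beta_2+\beta_3+2\beta_4$ decreases along every edge.

The edges belonging to a transition $\xi\to\xi'$ are
$$(\xi,v_b\gamma)\longrightarrow(\xi',v_a\gamma).$$
Here $\gamma$ has layer 0 and satisfies $\{a,b\}\subseteq\operatorname{supp}\gamma\subseteq\{1,\dots,5\}$. For a zero test we also require $j\notin\operatorname{supp}\gamma$.

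Consider the linear map
$$k\{\text{edges}\}\oplus k\longrightarrow k\{\text{configurations}\}\big/k\{\text{accepting configurations}\}.$$
It sends an edge to its source minus its target. It sends the extra basis vector to the initial configuration, which has $\beta=(s-1)\mathbf 1_4$.

Both sides are direct sums of $O(|\mathcal M|)$ spaces $\pi_{\ell,\tau}T_s$, the extra summand being $\pi_{1,\{4\}}T_s$. The map is an explicit matrix over $\Gamma$. It therefore equals $E\otimes_\Gamma T_s$ for a map $E$ between sums of modules $\pi_{\ell,\tau}\Gamma$, which we place in degree 1.

On the span of the edges, the map is injective by triangularity. The cokernel of this restriction has the non-accepting sinks as a basis, and each configuration is congruent to the sink it reaches. Hence the whole map has a one-dimensional kernel if the initial configuration reaches an accepting state, and it is injective otherwise. Since $s-1\ge2^{2^n}$, the supply lasts until $\mathcal M$ halts. ∎

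By Corollary 5, it is thus EXPSPACE-hard to decide whether the syzygies of a list of quadrics are generated in degree at most 4.

### Proof of Theorem C

Take $k[W^{n+1}]=k[x,y]$ and $s=s_n$. For each layer 1 element $\beta$ of $T_s$ with support in $\{1,2,3\}$, take two generators $[\beta]$ and $[\beta]'$ of degree 0. Impose the relations
$$x[v_1\gamma]=y[v_2\gamma],\qquad x[v_1\gamma]'=x[v_2\gamma]',\qquad x[\beta]=x[\beta]'\ \text{ if }\beta_1\beta_2=0 .$$
Here $\gamma$ has layer 0 and $\{1,2\}\subseteq\operatorname{supp}\gamma\subseteq\{1,2,3\}$.

As in Lemma 6, this presentation comes from a fixed matrix over $\Gamma[x,y]$. Truncating its target in degrees at least 1 gives a terminal complex $E$ that is independent of $n$.

For each value $j=\beta_1+\beta_2$, the relations describe two paths of length $j$ joined at their ends. After inverting $xy$, the module $H_0(E\otimes_\Gamma T_s)$ therefore becomes
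$$\bigoplus_{j=0}^{s-1}k[x^{\pm1},y^{\pm1}]/(x^j-y^j).$$
Each $j$ with $1\le j<s$ that is nonzero in $k$ contributes an associated prime corresponding to a primitive $j$-th root of unity. These primes are distinct.

By Proposition 4, $A$ has at least $(s-1)/2\ge2^{2^n}$ associated primes over $k[x,y]$. Since $S$ is Noetherian, each is the contraction of an associated prime of $A$ over $S$. ∎

## 7. From syzygies to prime ideals

We use the Rees-like algebra of McCullough and Peeva [MP]:
$$D=S[I\theta,\theta^2]=S[\theta^2]\oplus I[\theta^2]\,\theta\ \subseteq\ S[\theta],\qquad\deg\theta=1 .$$
It is a domain, and it remains one after any field extension.

Let $S^+=S[y_1,\dots,y_m,z]$, with $\deg y_i=3$ and $\deg z=2$. Let $P^+$ be the kernel of the surjection $S^+\to D$ given by $y_i\mapsto f_i\theta$ and $z\mapsto\theta^2$. Define
$$Q^+=\big(y_iy_j-zf_if_j : 1\le i\le j\le m\big)+\Big(\sum g_iy_i:(g_i)\in\operatorname{Syz}'\Big)\subseteq P^+ .$$
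This ideal is generated in degrees 4, 5 and 6.

**Lemma 7.** *Up to a degree shift, $P^+/Q^+\cong(\operatorname{Syz}/\operatorname{Syz}')[z]$, with each $y_i$ acting as zero.*

*Proof.* Put $M=S^m/\operatorname{Syz}'$, and let $f:M\to I$ be the natural map. The Koszul syzygies have degree 4, so $f(g)g'=f(g')g$ for all $g,g'\in M$. Hence the product $g\cdot g'=zf(g)f(g')$ makes $S[z]\oplus M[z]$ a commutative associative ring.

There is a ring map from $S^+/Q^+$ to this ring, sending the $y_i$ to the generators of $M$. The natural $S[z]$-linear map in the other direction is surjective, by the relations $y_iy_j=zf_if_j$. The composite is the identity on $S[z]\oplus M[z]$, so both maps are isomorphisms.

Under this identification, the kernel of the map to $D$ is $(\ker f)[z]$, and the $y_i$ kill it. ∎

To obtain a standard grading, we use a variant of the standardizations in [MP, MMM]. Let
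$$\tilde S=S[a_i,b_i,c_i:0\le i\le m],$$
with all variables of degree 1. Embed $S^+$ in $\tilde S$ by
$$z\mapsto a_0b_0+c_0^2,\qquad y_i\mapsto a_i^2b_i+c_i^3 .$$
The ring $\tilde S$ is graded free of finite rank over $S^+[a,b]$, with a basis of monomials in the $c_i$ that includes 1. In particular, extension to $\tilde S$ is faithfully flat and preserves graded Betti numbers.

Prime ideals extend to prime ideals. To see this, let $D_0$ be a domain, let $y\in D_0$, and let $j\ge1$. The ring $D_0[a,b,c]/(a^jb+c^{j+1}-y)$ is free over $D_0[a,b]$, so $a$ is a nonzerodivisor on it. Inverting $a$ gives the domain $D_0[a^{\pm1},c]$, so the ring itself is a domain. Apply this once for each substituted variable.

Put $P=P^+\tilde S$ and $Q=Q^+\tilde S$. Then $P$ is geometrically prime, and $Q$ is generated in degrees 4, 5 and 6.

### Proof of Theorem A

Take $r=2$, and take $n$, $\mathcal M$ and $E$ as in Lemma 6. The algebra $\Lambda$, the module $\Theta_{s_0}$ and a presentation of $B$ are fixed finite data. So the quadrics $f_i$ can be computed in polynomial time. Their syzygies of degree at most 4 are found by solving linear systems of polynomial size. Hence generators of $Q$ can be computed in polynomial time.

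If $\mathcal M$ rejects, then $\operatorname{Syz}=\operatorname{Syz}'$, and $Q=P$ is geometrically prime.

If $\mathcal M$ accepts, then $\operatorname{Syz}/\operatorname{Syz}'$ is a shifted copy of $k$. Let $\mathfrak m$ be the homogeneous maximal ideal of $S$. Lemma 7 gives, up to a shift of the first term, an exact sequence
$$0\to\tilde S/\mathfrak q\to\tilde S/Q\to\tilde S/P\to0,\qquad \mathfrak q=(\mathfrak m,y_1,\dots,y_m)\tilde S .\tag{7}$$
Here $\mathfrak q$ is a prime of positive dimension that strictly contains $P$.

Let $J\subset\operatorname{Sym}(\tilde S_3)$ define the third Veronese ring of $\tilde S/Q$. It is generated by the quadratic Veronese binomials together with lifts of a spanning set of $Q_6$. These are quadrics, and they can be computed in polynomial time.

In the rejecting case, $J$ is geometrically prime. In the accepting case, apply the Veronese functor to (7). The last term becomes the domain $(\tilde S/P)^{(3)}$. The first becomes a torsion-free module of rank one over its proper quotient domain $(\tilde S/\mathfrak q)^{(3)}$. So $J$ has one minimal and one embedded prime, and each contributes 1 to $\operatorname{amult}(J)$.

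The same argument applies after any field extension. Since EXPSPACE is closed under complement, hardness holds with either case as the positive answer. ∎

### Proof of Theorem B

Take $E=0$ and $W^{n+1}=0$. By Corollary 5 and Lemma 7, $P=Q$. So $P$ is geometrically prime and generated in degree at most 6. Since $m=O(n)$, the ring $\tilde S$ has $O(n)$ variables. Put $\tilde D=\tilde S/P$.

**Part 1.** The socle element in Proposition 4 gives
$$H^1_{\mathfrak m}(I)_\delta\cong H^0_{\mathfrak m}(A)_\delta\neq0 .$$
The ring $\tilde D$ is finite over $S[z,a,b]$ and has $I[z,a,b](-1)$ as a direct summand. The top local cohomology of $k[z,a,b]$ has index $2m+3$, and it is nonzero in every degree at most $-(2m+4)$.

Put $h=2m+4$. The Künneth formula for local cohomology at the homogeneous maximal ideal gives
$$H^h(\tilde D)_j\ne0\qquad\text{for every }j\le\delta+1-h.\tag{8}$$
Therefore $\operatorname{reg}P>\operatorname{reg}\tilde D\ge\delta+1>2^{2^n}$.

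**Part 2.** Take $r=q+1$ and $d=4q+3$. Over $S[z]$ we have $D=S[z]\oplus I[z](-1)$, so Corollary 5 gives $t_i(D)\le2i+3$ for $i\le q$. Adjoin the degree 3 variables $y_j$, using the long exact sequences of Koszul homology, and then extend to $\tilde S$. This gives
$$t_i(\tilde D)\le3i+3\qquad(i\le q).$$

For $0\le l<d$, let $V_l=\bigoplus_{j\ge0}\tilde S_{l+jd}$, regarded as a module over $\operatorname{Sym}(\tilde S_d)$ generated in degree 0. Green's vanishing theorem, in the characteristic-free form [BCR, Corollary 4.2], states that
$$t_i(V_l)<1+i+\frac{i-l}{d}.$$
For $i\le q$, it gives $t_i(V_0)\le i+1$, and $t_i(V_l)\le i$ whenever $l\ge q$.

Apply the $d$-th Veronese functor to the minimal free resolution of $\tilde D$. The term in position 0 becomes $V_0$. The terms in positions $1,\dots,q$ are sums of modules $\tilde S(-e)$ with $1\le e\le3q+3$. These become $V_{d-e}(-1)$, with $d-e\ge q$. By (F1),
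$$t_i(\tilde D^{(d)})\le i+1\qquad(i\le q).$$
Eliminating linear equations preserves these bounds and the regularity. The resulting ideal is geometrically prime, has $O(n^d)$ variables, and satisfies $N_q$.

Local cohomology commutes with the Veronese functor, so (8) gives
$$\operatorname{reg}\tilde D^{(d)}\ge h+\left\lfloor\frac{\delta+1-h}{d}\right\rfloor\ge\frac{\delta}{d}>\frac{2^{2^n}}{d}.\qquad ∎$$
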